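\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\sfF}{\mathsf{F}}
\newcommand{\defword}[1]{{\it #1}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
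\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Invariant Forms on Character Varieties]{Invariant Forms and Differential Operators on Character Varieties of Compact Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The mapping class group of a closed surface of genus at least two acts on each component of its character variety in a compact connected Lie group. We prove Goldman's conjecture that the invariant measurable differential forms are the polynomials in the symplectic forms. We also settle Andersen's conjecture that only scalar differential operators commute with the action: it holds exactly when the center of the Lie group has dimension at most one. For simple groups, we show that there is no invariant differential star product and that random products of mapping classes have simple Lyapunov spectrum. The proofs rest on an analysis of two-letter trace maps at small coupling.
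\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{S:Intro}

Let $g\ge 2$, let $G$ be a compact connected Lie group with Lie algebra $\g$, and let $c\in G$ be central. Let $F_{2g}$ be the free group on $a_1,b_1,\dots,a_g,b_g$, put $\zeta=\prod_i a_ib_ia_i^{-1}b_i^{-1}$, and let $\overline X$ be a connected component of
\begin{equation}\label{E:Variety}
\{\rho\in\Hom(F_{2g},G):\rho(\zeta)=c\}/G .
\end{equation}
The automorphisms of $F_{2g}$ that fix $\zeta$ form the \defword{mapping class group} $\Mod$ of the genus $g$ surface with one boundary component. An element $\phi$ acts on $\overline X$ by $\rho\mapsto\rho\circ\phi^{-1}$. In the language of substitutions, these transformations are \defword{trace maps}. For $c=1$, the space \eqref{E:Variety} is the \defword{character variety} of the closed surface $\Sigma$ of genus $g$, and the action is that of the mapping class group of $\Sigma$. Other values of $c$ give, for example, the moduli spaces of stable bundles of coprime rank and degree with fixed determinant.

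We work on the open dense manifold $X\subset\overline X$ of representations whose centralizer is the center of $G$. Its tangent space at $[\rho]$ is $H^1(\Sigma,\g_{\Ad\rho})$. Each $\Ad$-invariant symmetric bilinear form $\beta$ on $\g$ defines, through the cup product, an invariant closed $2$-form $\omega_\beta$, which is symplectic when $\beta$ is nondegenerate \cite{Gol84}. We fix an invariant inner product and write $\omega$ for its form. All measure-theoretic statements refer to the symplectic volume, normalized to have mass one.

The action is ergodic, by work of Goldman \cite{Gol97} and Pickrell and Xia \cite{PX02,PX03}. Ergodicity has since been proved for various subgroups, see \cite{FuM13}, \cite{Ban26}, and the survey \cite{CMS26}. In \cite[Conjecture 2.2]{Gol06}, Goldman conjectured that the forms $\omega_\beta$ generate the algebra of all invariant measurable differential forms. Ergodicity is the case of degree zero and, like ergodicity, the conjecture must be read on one component at a time. We know of no earlier proof of it for any nonabelian $G$.

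Call a subgroup $\Gamma\le\Mod$ \defword{twist-rich} if it contains a nontrivial power of the Dehn twist about each nonseparating simple closed curve. The group $\Mod$ and its subgroups of finite index are examples. \emph{Throughout the paper, $\Gamma$ is twist-rich.}

\begin{theorem}\label{T:Forms}
Every $\Gamma$-invariant measurable differential form on $X$ agrees almost everywhere with a polynomial, with constant coefficients, in the forms $\omega_\beta$.
\end{theorem}

The same problem list records a conjecture of Andersen \cite[Conjecture 2.3]{Gol06}: a differential operator that commutes with the mapping class group is a scalar. The answer depends on the center $\fz$ of $\g$. Multiplying the generators by central elements gives an action of a torus on $\overline X$, with Lie algebra $V_0=H^1(\Sigma,\R)\otimes\fz$. Thus each $p\in\Sym(V_0)$ defines a differential operator $\partial_p$.

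\begin{theorem}\label{T:Operators}
The real differential operators on $C^\infty(X)$ that commute with $\Gamma$ are exactly the $\partial_p$ with $p$ invariant under $\Sp(H^1(\Sigma,\R))$. They are all scalars if and only if $\dim\fz\le1$. In particular, Andersen's conjecture holds for every semisimple $G$ and for $\mathrm U(n)$.
\end{theorem}

A related question comes from quantization. A \defword{differential star product} is an associative product $f\star h=fh+\sum_{k\ge1}\hbar^kC_k(f,h)$ in which the $C_k$ are bidifferential operators and $C_1(f,h)-C_1(h,f)$ is a nonzero constant multiple of the Poisson bracket $\{f,h\}$. It is \defword{invariant} if every $C_k$ is. For $\SU(2)$, skein theory gives an invariant deformation of the algebra of regular functions \cite{BFK99}, with no requirement that it be differential. Andersen \cite{And12} used Hitchin's connection to construct an invariant star product on smooth functions, subject to a cohomological condition. We show that an invariant differential star product cannot exist.

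\begin{theorem}\label{T:Star}
If $\g$ is simple, then $X$ carries no $\Gamma$-invariant differential star product and no $\Gamma$-invariant measurable affine connection.
\end{theorem}

The derivative of the action is a nonabelian analogue of the Kontsevich--Zorich cocycle \cite{FG17}, for which Avila and Viana proved simplicity of the Lyapunov spectrum \cite{AV07}. Random dynamics on two-dimensional relative character varieties is studied in \cite{Chu20} and \cite{CDM24}, and the infinitesimal random dynamics of certain Veech groups, for $\SU(2)$, in \cite{FGLM26}. Our next result holds in every genus $g\ge2$ and every rank. Let $\|\phi\|$ be the largest word length of the image of a generator under $\phi^{\pm1}$.

\begin{theorem}\label{T:Lyapunov}
Let $\g$ be simple and $\dim X=2n$. Let $\mu$ be a probability measure on $\Gamma$ whose support generates $\Gamma$ as a group, with $\sum\mu(\phi)\log\|\phi\|<\infty$. Then the Lyapunov exponents of the random products with law $\mu$, with respect to the symplectic volume, are
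$$\chi_1>\dots>\chi_n>0>-\chi_n>\dots>-\chi_1 .$$
\end{theorem}

Behind these results is the computation of the algebraic hull, in Zimmer's sense \cite{Zim84}, of the derivative cocycle. Write $\g=\fz\oplus\g_1\oplus\dots\oplus\g_m$ with $\g_i$ simple. Then $T_xX=V_0\oplus V_1\oplus\dots\oplus V_m$, where $V_i=H^1(\Sigma,(\g_i)_{\Ad\rho})$ for $i\geq1$. This space is acted on by
$$H_x=\Sp(H^1(\Sigma,\R))\times\Sp(V_1)\times\dots\times\Sp(V_m).$$

\begin{theorem}\label{T:Hull}
If $L$ is a $\Gamma$-invariant measurable subbundle of a tensor bundle over $X$, then $H_x$ preserves $L_x$ for almost every $x$. A $\Gamma$-invariant measurable tensor field is fixed by $H_x$ at almost every $x$.
\end{theorem}

One step of our method resembles Mei's work on substitution Schr\"odinger operators \cite{Mei14}, which extends that of Damanik and Gorodetski \cite{DG11}. There, a two-letter trace map is factored into copies of an elementary map $U$ and a permutation. On the compact part of the Cayley cubic, which consists of the commuting pairs in $\SU(2)$, these maps are factors of linear maps. The effect of a small coupling $\lambda$ is then read off from a quadratic form, and gaps are shown to open linearly in $\lambda$.

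A similar picture holds with $G$ in place of $\mathrm{SL}_2$. The map $U$ is a Dehn twist. At a commuting pair, the shears of the two twists of a handle generate a single copy of $\mathfrak{sl}_2$, which has far too many invariants. When the coupling is turned on, the angles between the two Cartan subalgebras open linearly, at distinct rates given by a quadratic form. This splits $\mathfrak{sl}_2$ into independent copies and produces symplectic transvections. Analyticity then carries the conclusion from small coupling to almost every point of every component.

Our arguments say nothing about a single pseudo-Anosov map, or about the Torelli group, which is not twist-rich. Theorem~\ref{T:Lyapunov} concerns random walks, and we do not prove its analogue for the extended Teichm\"uller flow of \cite{FG17}.

Section~\ref{S:Background} collects standard facts. Section~\ref{S:Twists} shows that invariant subbundles are preserved by the shears of Dehn twists, and that the twist directions span the tangent space. Section~\ref{S:Angles} contains the small coupling computation. Theorem~\ref{T:Hull} is proved in Section~\ref{S:Hull}, Theorems~\ref{T:Forms} and~\ref{T:Operators} in Section~\ref{S:Forms}, Theorem~\ref{T:Star} in Section~\ref{S:Star}, and Theorem~\ref{T:Lyapunov} in Section~\ref{S:Lyapunov}.

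\section{Background on Character Varieties}\label{S:Background}

Fix a maximal torus $T$ with Lie algebra $\ft$, and put $\g'=[\g,\g]$. For $A\in G$, let $\fc(A)=\ker(\Ad A-1)$ and let $P_A$ be the orthogonal projection of $\g$ onto $\fc(A)$. The element $A$ is \defword{regular} if $\dim\fc(A)=\dim\ft$. The remaining elements form a set of codimension at least three.

By a \defword{curve} we always mean an isotopy class of nonseparating simple closed curves. A \defword{standard pair} is a pair $(a,b)=(\phi(a_1),\phi(b_1))$ with $\phi\in\Mod$. It comes with the remaining generators $\phi(a_i),\phi(b_i)$, $i\ge2$. We use three facts from \cite{FaM12}. Twists about curves generate $\Mod$. Two curves that meet once are represented by a standard pair. Any two curves are joined by a chain in which consecutive curves meet once.

\begin{theorem}\label{T:Known}\quad
\begin{enumerate}
\item {\rm(\cite{Gol84,Hue95,Hue96})} $X$ is a connected real analytic manifold of finite symplectic volume, open and dense in $\overline X$.
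\item {\rm(\cite{AMM98})} Let $\tilde G$ be the universal cover of $[G,G]$. The fibers of the map $\tilde G^{2g}\to\tilde G$ defined by $\zeta$ are connected. Hence there is a central $\tilde c\in\tilde G$ such that the whole fiber over $\tilde c$ projects into $\overline X$.
\item {\rm(\cite{Gol97,PX02,PX03})} $\Mod$ acts ergodically on $X$.
\end{enumerate}
\end{theorem}

The next lemma lets us pass from two letters to an arbitrary component.

\begin{lemma}\label{L:Restriction}
Let $(a,b)$ be a standard pair. On the manifold of representations lying over $X$, the map $\rho\mapsto(\rho(a),\rho(b))\in G^2$ is a submersion almost everywhere. In particular, preimages of null sets are null.
\end{lemma}

\begin{proof}
We may assume that $(a,b)=(a_1,b_1)$. By connectedness and analyticity, one point of submersion suffices. The commutator map $\tilde G^2\to\tilde G$ is onto \cite{Got49} and analytic, so it is a submersion almost everywhere. By Sard's theorem, for almost every $(A_1,B_1)\in\tilde G^2$ the element $[A_1,B_1]^{-1}\tilde c$ is a regular value of this map. Choose such a pair that generates a dense subgroup, solve $[A_2,B_2]=[A_1,B_1]^{-1}\tilde c$, and send the other generators to $1$. The projection to $G$ lies over $X$. At this point, any variation of the first pair can be compensated by a variation of the second.
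\end{proof}

\section{Trace Maps of Dehn Twists}\label{S:Twists}

\subsection{Twists as Shears}
Let $(a,b)$ be a standard pair, let $\gamma$ be the curve of $a$, and write $(A,B)=(\rho(a),\rho(b))$. Up to inversion, the twist $\tau=\tau_\gamma$ acts by
$$(A,B)\mapsto(A,BA)$$
and leaves the other generators alone. For $\SU(2)$, in the coordinates $(x,y,z)=\frac12(\tr BA,\tr B,\tr A)$, this is the map $U(x,y,z)=(2xz-y,x,z)$ of \cite{Mei14}.

Consider open sets $D\subset\ft$ on which $\exp$ is injective and for which $\exp D$ is semialgebraic, consists of regular elements, and is disjoint from its nontrivial Weyl translates. Let $X_D$ be the open set of classes having a representative with $A\in\exp D$. Such a representative is unique up to conjugation by $T$. By Lemma~\ref{L:Restriction}, countably many sets $X_D$ cover almost all of $X$.

On $X_D$ define $I:X_D\to D$ by $A=\exp I$, and an action of $T$ by $R_t:(A,B)\mapsto(A,Bt)$. This action preserves $I$, and $\tau(x)=R_{\exp I(x)}(x)$. By Goldman's theorem \cite{Gol86}, $s\mapsto R_{\exp sv}$ is the Hamiltonian flow of $\pm\langle I,v\rangle$. The sign depends on conventions and will not matter.

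For $x\in X_D$, put
$$q_{\gamma,x}=\tfrac12|I-I(x)|^2,\qquad \Psi^x_s(y)=R_{\exp s(I(y)-I(x))}(y).$$
The germ of $q_{\gamma,x}$ at $x$ is half the squared distance between conjugacy classes, so it depends only on $\gamma$ and $x$. The flow $\Psi^x_s$ has Hamiltonian $\pm q_{\gamma,x}$ and fixes $x$, and
\begin{equation}\label{E:Shear}
\tau^k=R_{\exp kI(x)}\circ\Psi^x_k\qquad(k\in\Z).
\end{equation}

Let $\iota_a:\fc(A)\to T_xX$ send $v$ to the velocity of $(A,B\exp sv)$ at $s=0$. Its image $E_\gamma(x)$ is isotropic. For $e\in T_xX$, write $e^2$ for the endomorphism $u\mapsto\omega(e,u)e$. Then $D_x\Psi^x_s=1\pm sN_\gamma(x)$, where
\begin{equation}\label{E:N}
N_\gamma(x)=\sum_j(\iota_av_j)^2
\end{equation}
for any orthonormal basis $(v_j)$ of $\fc(A)$. Note that $N_\gamma\circ N_\gamma=0$.

For the curve of $b$, the corresponding map $\iota_b$ sends $w\in\fc(B)$ to the velocity of $(A\exp sw,B)$. The derivative of $I$ along this vector is $P_Aw$. Therefore
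\begin{equation}\label{E:Pairing}
\omega(\iota_av,\iota_bw)=\pm\langle v,w\rangle,
\end{equation}
which is Goldman's product formula for curves that meet once.

\begin{lemma}\label{L:Ergodic}
$\Gamma$ acts ergodically on $X$.
\end{lemma}

\begin{proof}
Let $f\in L^2(X)$ be invariant under $\tau^k$, $k\ne0$. On $X_D$, expand $f=\sum f_\psi$ according to the characters $\psi$ of $T$. Then $\psi(\exp kI)f_\psi=f_\psi$. By Lemma~\ref{L:Restriction}, $\exp kI(x)$ generates a dense subgroup of $T$ for almost every $x$, so $f_\psi=0$ for $\psi\ne1$. Hence $f$ is $\tau$-invariant. A $\Gamma$-invariant function is therefore $\Mod$-invariant, and Theorem~\ref{T:Known} applies.
\end{proof}

\subsection{Invariant Subbundles}
Let $J^d$ be the bundle of $d$-jets of real functions on $X$. A \defword{jet tensor bundle} is a tensor product of copies of $J^d$ and its dual. Since $J^1=\R\oplus T^*X$, every ordinary tensor bundle is a natural subbundle of one of these. The flow $\Psi^x_s$ acts on the fiber over $x$ as $\exp(s\calN_{\gamma,x})$. On $J^d_x$, the generator is $\pm\{q_{\gamma,x},\cdot\}$. It preserves the filtration by order of vanishing and acts on the graded pieces through $N_\gamma(x)$. Thus $\calN_{\gamma,x}$ is nilpotent.

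Shears are used in a similar way to exclude invariant line fields on complex surfaces in \cite{CD25}.

\begin{lemma}\label{L:Subbundle}
Let $L$ be a measurable subbundle of a jet tensor bundle, invariant under a nontrivial power of $\tau_\gamma$. Then $\calN_{\gamma,x}L_x\subset L_x$ for almost every $x$. A measurable section invariant under such a power is annihilated by $\calN_{\gamma,x}$ almost everywhere.
\end{lemma}

\begin{proof}
Choose a $T$-invariant metric on the bundle over $X_D$. For a subspace $L'$ of the fiber over $x$, with orthogonal projection $\Pi$, let $\delta(x,L')=\|(1-\Pi)\calN_{\gamma,x}\Pi\|$. The map $R_t$ acts isometrically and conjugates $\Psi^x_s$ to $\Psi_s^{R_tx}$. If $\tau^k$ preserves $L$, then \eqref{E:Shear} gives
$$\delta(\tau^kx,L_{\tau^kx})=\delta\big(x,\exp(k\calN_{\gamma,x})L_x\big).$$
The Pl\"ucker coordinates of $\exp(s\calN_{\gamma,x})L_x$ are polynomials in $s$. Hence this subspace converges as $s\to\infty$, and its limit is $\calN_{\gamma,x}$-invariant. So the left side tends to $0$ along the multiples of the given power. Poincar\'e recurrence forces $\delta(x,L_x)=0$ almost everywhere. For a section, apply this to its span: a nilpotent map that preserves a line annihilates it.
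\end{proof}

\subsection{The Twist Directions Span}

\begin{proposition}\label{P:Span}
For almost every $x$, we have $\sum_\gamma E_\gamma(x)=T_xX$.
\end{proposition}

\begin{proof}
Let $\Xi$ be the set of Hamiltonian vector fields of the functions $f(\rho(\gamma))$, where $\gamma$ is an oriented curve and $f$ is a real polynomial class function on $G$. These fields are analytic on $X$. On $X_D$, those attached to $\gamma$ span $E_\gamma$, and they are combinations of the generators of the $T$-action with coefficients depending only on $I$. Let $W_x$ be the span of $\Xi$ at $x$. This field of subspaces is $\Mod$-invariant, and it is an analytic subbundle on the open set $X^\circ$ of full measure where its dimension $w$ is maximal. We must show that $w=\dim X$.

First, $W$ is involutive on $X^\circ$. Indeed, by Lemma~\ref{L:Subbundle} and \eqref{E:Shear}, for almost every $x\in X^\circ\cap X_D$ we have $(R_t)_*W_x=W_{R_tx}$ for all $t$ in the dense subgroup $\exp(\Z I(x))$. By continuity this holds for all $t$ near $1$. So the bracket of a generator of the $T$-action with a local section of $W$ lies in $W$ almost everywhere. As $\gamma$ varies, these generators span $W$. Thus $W$ is involutive almost everywhere, and by continuity on all of $X^\circ$.

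Next, embed $\overline X$ in a Euclidean space by finitely many conjugation-invariant polynomials. Let $\mathcal A_d$ be the finite-dimensional space of functions on $X$ given by polynomials of degree at most $d$ in these coordinates, and set
$$\mathcal I_d(x)=\{f\in\mathcal A_d:\ \xi_1\cdots\xi_kf(x)=0\text{ for all }k\ge0\text{ and }\xi_i\in\Xi\}.$$
By analyticity, $\mathcal I_d$ is constant along each trajectory of each $\xi\in\Xi$. For $x\in X_D$, the points $x$ and $\tau_\gamma x$ lie on such a trajectory. Thus $\mathcal I_d$ is a measurable $\Mod$-invariant map into the set of subspaces of $\mathcal A_d$, and it is constant almost everywhere by ergodicity. A function in this constant subspace vanishes almost everywhere. Hence, for almost every $x$, we have $\mathcal I_d(x)=0$ for all $d$.

Choose such an $x\in X^\circ$ that lies in a set $X_D$ for every curve, and choose $\gamma_1,\dots,\gamma_k$ with $\sum E_{\gamma_i}(x)=W_x$. On a small semialgebraic neighborhood of the identity in $T^k$, consider
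$$(t_1,\dots,t_k)\mapsto R^{\gamma_1}_{t_1}\circ\dots\circ R^{\gamma_k}_{t_k}(x).$$
Its image lies in the local leaf of $W$ through $x$ and contains a neighborhood of $x$ in that leaf. By the Tarski--Seidenberg theorem the image is semialgebraic, so its Zariski closure also has dimension $w$. If $w<\dim X$, some polynomial vanishes on this image and not on all of $X$. It gives a nonzero element of some $\mathcal I_d(x)$, a contradiction.
\end{proof}

\section{Linear Opening of the Principal Angles}\label{S:Angles}

For regular $A,B\in G$, define
$$K(A,B)=P_AP_B\big|_{\fc(A)\cap\g'}.$$
This operator is symmetric and preserves each $\fc(A)\cap\g_i$. Its eigenvalues are the squared cosines of the principal angles between the two Cartan subalgebras of $\g'$. In this section, we prove

\begin{proposition}\label{P:Angles}
For almost every $(A,B)\in G^2$, the elements $A$, $B$, $BA$ are regular and the following hold.
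\begin{enumerate}
\item The eigenvalues of $K(A,B)$ are simple and lie in $(0,1)$.
\item For each $i$, only scalars commute with both $K(A,B)$ and $K(A,BA)$ on $\fc(A)\cap\g_i$.
\item If $\g'\ne0$, there is $u\in\g$ with $\frac{d}{ds}\big|_{s=0}\tr K(A,e^{su}Be^{-su})\ne0$.
\end{enumerate}
\end{proposition}

\begin{remark}
For $\SU(2)$, the operator $K$ is a number, and the Fricke--Vogt invariant is
$$x^2+y^2+z^2-2xyz-1=-(1-y^2)(1-z^2)(1-K).$$
Thus $1-K$ is an operator-valued substitute for this invariant, and $K=1$ corresponds to the Cayley cubic. As in \cite{Mei14}, it will have order $\lambda^2$ at coupling $\lambda$.
\end{remark}

We may assume that $\g'\neq0$. Let $\alpha_1,\dots,\alpha_r\in\ft\cap\g'$ be the simple roots, normalized so that $v\in\ft$ acts on the real root plane of $\alpha_j$ as $\langle\alpha_j,v\rangle$ times a quarter turn. Let $\psi_j$ be the corresponding characters of $T$. They are independent, so we can choose $A,B_0\in T$ such that $A$, $B_0$, $B_0A$ are regular and the numbers
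$$\kappa_j=\frac{|1-\psi_j(B_0)|^2}{|1-\psi_j(B_0A)|^2}$$
are distinct. Let $u=\sum u_j$, where $u_j$ lies in the root plane of $\alpha_j$ and $|u_j|^2=m_j>0$. We turn on the coupling by setting
$$B_\lambda=e^{\lambda u}B_0e^{-\lambda u}.$$

\begin{lemma}\label{L:Opening}
Let $C:\R^r\to\ft\cap\g'$ send the standard basis to the simple roots. Then
$$K(A,B_\lambda)=1-\lambda^2Q+O(\lambda^3),\qquad K(A,B_\lambda A)=1-\lambda^2Q'+O(\lambda^3),$$
where $Q=C\diag(m_j)C^{T}$ and $Q'=C\diag(\kappa_jm_j)C^{T}$.
\end{lemma}

\begin{proof}
We have $\fc(B_\lambda)=\Ad(e^{\lambda u})\ft$. For a unit vector $v\in\ft\cap\g'$,
$$\langle(1-K(A,B_\lambda))v,v\rangle=\operatorname{dist}\big(\Ad(e^{-\lambda u})v,\ft\big)^2=\lambda^2|[u,v]|^2+O(\lambda^3),$$
and $|[u,v]|^2=\sum m_j\langle\alpha_j,v\rangle^2$. This is the first formula.

The conjugation map $G/T\times T\to G$ is a local diffeomorphism over regular elements. So $B_\lambda A$ lies in the conjugate of $T$ by $\exp(\lambda u'+O(\lambda^2))$ for some $u'\in\ft^\perp$. Comparing terms of first order gives
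$$(1-\Ad(B_0A))u'=(1-\Ad B_0)u.$$
Hence $u'=\sum u_j'$ with $u_j'$ in the root plane of $\alpha_j$ and $|u_j'|^2=\kappa_jm_j$. The same computation gives the second formula.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:Angles}]
The pairs with $A,B,BA$ regular form a connected open set of full measure, on which the three projections are analytic. Each of (1)--(3) fails on an analytic subset. It therefore suffices to verify them at $(A,B_\lambda)$ for small $\lambda>0$.

Take $m_j=\epsilon^j$. Since $C$ is invertible, the min-max principle shows that the $j$th largest eigenvalue of $Q$ is comparable to $\epsilon^j$, with constants depending only on $C$. Fix $\epsilon>0$ so small that these positive eigenvalues are distinct. Lemma~\ref{L:Opening} now gives (1). In other words, the principal angles open linearly in $\lambda$ at distinct rates.

The operator $Q'Q^{-1}=C\diag(\kappa_j)C^{-1}$ has simple spectrum, and its eigenvectors are the simple roots. A subspace of $\ft\cap\g_i$ invariant under $Q$ and $Q'$ is therefore spanned by simple roots. So is its orthogonal complement, because $Q$ and $Q'$ are symmetric. The Dynkin diagram of $\g_i$ is connected, so the subspace is zero or everything. An operator commuting with $Q$ is diagonalizable over $\R$, and if it also commutes with $Q'$, its eigenspaces are invariant under both. Thus it is a scalar. Having scalar commutant is an open condition on pairs of operators, so (2) follows by applying Lemma~\ref{L:Opening} to the two operators $\lambda^{-2}(1-K)$.

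Finally, $\frac{d}{d\lambda}\tr K(A,B_\lambda)=-2\lambda\tr Q+O(\lambda^2)\ne0$, which is (3).
\end{proof}

\begin{definition}
A point $x=[\rho]$ is \defword{generic} if it lies in a set $X_D$ for every curve, satisfies Proposition~\ref{P:Span}, and has the following property. For every standard pair, the map of Lemma~\ref{L:Restriction} is a submersion at $\rho$, and $(\rho(a),\rho(b))$ satisfies Proposition~\ref{P:Angles}.
\end{definition}

There are countably many standard pairs, so almost every point is generic.

\section{The Algebraic Hull}\label{S:Hull}

In this section, we prove Theorem~\ref{T:Hull} by means of

\begin{proposition}\label{P:LieAlgebra}
At a generic point $x$, the Lie algebra $\fh$ generated by the $N_\gamma(x)$ is the image of the Lie algebra of $H_x$ in $\fsp(T_xX)$.
\end{proposition}

We recall a classical fact about transvections, familiar from the monodromy of Lefschetz pencils (compare \cite[\S4.4]{Del80}). Call two vectors \defword{adjacent} if their symplectic product is nonzero.

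\begin{lemma}\label{L:Transvections}
Let $\Delta$ be a spanning subset of a symplectic vector space $V$ that is connected under adjacency. Then the $e^2$ with $e\in\Delta$ generate $\fsp(V)$.
\end{lemma}

\begin{proof}
Under the identification $\fsp(V)=\Sym^2V$, we have $[e^2,u^2]=2\omega(e,u)\,eu$. Suppose that the generated algebra contains $\Sym^2V'$ for a subspace $V'$, and that $e\in\Delta$ is adjacent to some vector of $V'$. The vectors of $V'$ adjacent to $e$ span $V'$, so the algebra contains $\Sym^2(V'+\R e)$. Starting from one vector of $\Delta$, the claim follows by induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:LieAlgebra}]
Let $(a,b)$ be a standard pair. Choose orthonormal bases $(v_j)$ of $\fc(A)$ and $(w_j)$ of $\fc(B)$ with $\langle v_j,w_k\rangle=\sigma_j\delta_{jk}$ and $\sigma_j\geq0$. The vectors with $\sigma_j=1$ form a basis of $\fz$. By Proposition~\ref{P:Angles}(1), the other $\sigma_j$ are distinct and positive, and each corresponding pair $v_j,w_j$ lies in a single ideal $\g_i$. Put $e_j=\iota_av_j$ and $f_j=\iota_bw_j$. By \eqref{E:N} and \eqref{E:Pairing},
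$$N_a=\sum e_j^2,\qquad N_b=\sum f_j^2,\qquad \big[[N_a,N_b],e_j^2\big]=-2\sigma_j^2\,e_j^2 .$$
Applying polynomials in $\operatorname{ad}[N_a,N_b]$ to $N_a$, we see that $\fh$ contains each $e_j^2$ with $\sigma_j<1$. In the same way it contains each $f_j^2$ with $\sigma_j<1$.

It follows that $\fh$ also contains the remaining part of $N_a$. This part acts on $V_0$ as $\hat a^2\otimes1$, where $\hat a$ is Poincar\'e dual to $a$, and as zero on the other summands. Every primitive integral class occurs as $\hat a$ up to sign, so these elements span $\fsp(H^1(\Sigma,\R))\otimes1$.

Fix $i\ge1$, let $\Delta_i$ be the set of nonzero $e\in V_i$ with $e^2\in\fh$, and consider from now on only the indices belonging to $\g_i$. We claim that all the $e_j$ and $f_j$ lie in one adjacency component of $\Delta_i$. The pair $(a,ba)$ is also standard. Denote its data by primes. Since $P_Aw_k'=\sigma_k'v_k'$, the vectors $e_j$ and $f_k'$ are adjacent exactly when $\langle v_j,v_k'\rangle\ne0$. If this bipartite graph were disconnected, the $v_j$ and the $v_k'$ of one component would span the same proper subspace of $\fc(A)\cap\g_i$. The orthogonal projection onto it would commute with $K(A,B)$ and $K(A,BA)$, contrary to Proposition~\ref{P:Angles}(2). As $f_j$ is adjacent to $e_j$, the claim follows.

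Thus each standard pair determines a component of $\Delta_i$, and this component contains a basis of $E_\gamma\cap V_i$ for both of its curves $\gamma$. Every nonzero vector of $E_\gamma\cap V_i$ is adjacent to a member of the component, because all the $\sigma_j$ are nonzero. Hence two standard pairs with a common curve determine the same component. By the chain property of curves, all standard pairs do. This component spans $V_i$ by Proposition~\ref{P:Span}, and Lemma~\ref{L:Transvections} gives $\fsp(V_i)\subset\fh$. The reverse inclusion in the proposition is clear from the decomposition of $N_a$ above.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Hull}]
By Lemma~\ref{L:Subbundle}, at almost every $x$ the subspace $L_x$ is preserved by all of the countably many $N_\gamma(x)$. By Proposition~\ref{P:LieAlgebra}, it is preserved by the connected group $H_x$. Likewise, an invariant tensor is annihilated by all the $N_\gamma(x)$ and hence fixed by $H_x$.
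\end{proof}

\section{Invariant Forms and Differential Operators}\label{S:Forms}

In this section, we settle the conjectures of Goldman and Andersen.

\begin{proof}[Proof of Theorem~\ref{T:Forms}]
The algebra of $H_x$-invariants in $\Lambda T_x^*X$ is the tensor product of the algebras of invariants in the $\Lambda V_i^*$. We apply the first fundamental theorem for the symplectic group \cite{Wey39}, which says that invariant tensors are generated by the symplectic form. For $i\ge1$, the invariants are generated by $\omega|_{V_i}$. For $i=0$, they are generated by the tensor products of the intersection form with symmetric bilinear forms on $\fz$. Together, these $2$-forms span exactly the space of the $\omega_\beta(x)$.

The relations among the $\omega_\beta(x)$ do not depend on $x$. Indeed, symplectic isomorphisms between the spaces $V_i$ at two points, together with the identity of $V_0$, match all these forms simultaneously. So there are monomials $\eta_1,\dots,\eta_k$ in the $\omega_\beta$ that form a basis of the $H_x$-invariants at every $x$. By Theorem~\ref{T:Hull}, an invariant measurable form equals $\sum f_j\eta_j$ almost everywhere. The measurable functions $f_j$ are uniquely determined, hence $\Gamma$-invariant, hence constant by Lemma~\ref{L:Ergodic}.
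\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Operators}]
Conjugation by a mapping class transforms $\partial_p$ according to its symplectic action on $H^1(\Sigma,\R)$. So $\partial_p$ commutes with $\Gamma$ when $p$ is invariant.

Conversely, let $\mathcal D\neq0$ commute with $\Gamma$. Its order at $x$ is a measurable invariant function, so it equals some $k$ almost everywhere. By continuity of the coefficients, the order is at most $k$ everywhere. The principal symbol is an invariant section of $\Sym^kTX$, so it is fixed by $H_x$ almost everywhere. The group $\Sp(V_i)$ has no invariants of positive degree in $\Sym(V_i)$. The symbol therefore takes values in the fixed space of $\Sp(H^1(\Sigma,\R))$-invariants in $\Sym^k(V_0)$, on which $\Gamma$ acts trivially. By ergodicity it is a constant $p$. Then $\mathcal D-\partial_p$ commutes with $\Gamma$ and is zero or has lower order, and we conclude by induction.

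If $\dim\fz\le1$, the only invariant $p$ are the constants. If $z_1,z_2\in\fz$ are independent and $(x_i,y_i)$ is a symplectic basis of $H^1(\Sigma,\R)$, then
$$p=\sum_{i=1}^g\big((x_i\otimes z_1)(y_i\otimes z_2)-(y_i\otimes z_1)(x_i\otimes z_2)\big)$$
is a nonzero invariant, and $\partial_p$ has order two.
\end{proof}

\section{Deformation Quantization}\label{S:Star}

In this section, $\g$ is simple and we prove Theorem~\ref{T:Star}. We need the analogue of Proposition~\ref{P:LieAlgebra} for higher jets. Let $\fm$ be the ideal of germs vanishing at $x$. In Darboux coordinates centered at $x$, let $\calP_k$ be the space of homogeneous polynomials of degree $k$. Under the Poisson bracket, $\calP_2\cong\fsp(T_xX)$, and the $\calP_k$ are absolutely irreducible, self-dual, pairwise nonisomorphic $\calP_2$-modules. By irreducibility,
\begin{equation}\label{E:Cubics}
\operatorname{span}\{\calP_3,\calP_k\}=\calP_{k+1}\qquad(k\ge1).
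\end{equation}

\begin{proposition}\label{P:Jets}
At a generic point $x$, the Lie algebra generated by the germs $q_{\gamma,x}$ maps onto $\fm^2/\fm^k$ for every $k\geq 3$.
\end{proposition}

\begin{proof}
By \eqref{E:Cubics}, it suffices to treat $k=4$. The image in $\fm^2/\fm^4=\calP_2\oplus\calP_3$ projects onto $\calP_2$ by Proposition~\ref{P:LieAlgebra}. Its intersection with $\calP_3$ is a submodule, so we only need to exclude that this intersection is zero. In that case the image is the graph of a $1$-cocycle $\calP_2\to\calP_3$, which by Whitehead's lemma is the bracket with a fixed cubic. After changing coordinates by the flow of this cubic, no $q_{\gamma,x}$ has a term of degree three.

Take a standard pair, and let $I_j$ and $I_k'$ be orthonormal components of the functions $I$ of its two curves. Expand $I_j-I_j(x)=\ell_j+s_j+\cdots$ with $\ell_j\in\calP_1$ and $s_j\in\calP_2$. The $\ell_j$ are independent, by \eqref{E:Pairing} and Proposition~\ref{P:Angles}(1). The absence of a cubic term means that $\sum\ell_js_j=0$. By exactness of the Koszul complex, $s_j=\sum_l\eta_{jl}\ell_l$ for a skew-symmetric matrix $\eta$ of linear forms. Define $\ell_k'$ and $\eta'$ in the same way for the second curve.

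Let $M$ be the matrix function $(\{I_j,I_k'\})$, and let $\xi\in T_xX$ be annihilated by all $\ell_j$ and $\ell_k'$. The Leibniz rule gives
$$\partial_\xi M=\eta(\xi)M(x)+M(x)\eta'(\xi)^T,$$
so $\partial_\xi\tr(MM^T)=0$ by skew-symmetry. By \eqref{E:Pairing}, $\tr(MM^T)=\tr K(A,B)$ near $x$.

On the other hand, since $x$ is generic, the variation of $(A,B)$ in Proposition~\ref{P:Angles}(3) lifts to a vector $\xi\in T_xX$. This variation preserves the conjugacy classes of $A$ and $B$, so all $\ell_j$ and $\ell_k'$ vanish on $\xi$. It changes $\tr K$ to first order, which is a contradiction.
\end{proof}

The last step is a form of the classical Groenewold--van Hove obstruction.

\begin{proof}[Proof of Theorem~\ref{T:Star}]
Let $C$ be a $\Gamma$-invariant bidifferential operator. As in Section~\ref{S:Forms}, its order is bounded, so its real and imaginary parts are invariant sections of some $(J^d\otimes J^d)^*$. By Lemma~\ref{L:Subbundle} and Proposition~\ref{P:Jets}, for almost every $x$ the form $C_x(f,h)=C(f,h)(x)$ satisfies
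$$C_x(\{q,f\},h)+C_x(f,\{q,h\})=0\qquad\text{for all }q\in\fm^2.$$
Taking $q\in\calP_2$, we find that $C_x(\calP_j,\calP_k)=0$ for $j\ne k$, and that $C_x$ is a multiple of the Poisson bracket on $\calP_1\times\calP_1$. Taking $q\in\calP_3$, $f\in\calP_{k-1}$, and $h\in\calP_k$, we find from \eqref{E:Cubics} that $C_x(\calP_k,\calP_k)=0$ for $k\ge2$. Hence
$$C(f,h)=s\,fh+t\,\{f,h\}.$$
The coefficients $s$ and $t$ are constant by ergodicity, and the identity holds everywhere by continuity.

In an invariant star product, both $C_1$ and $C_2$ have this form, and the coefficient $t$ of $C_1$ is nonzero. Expand $(f_1\star f_2)\star f_3=f_1\star(f_2\star f_3)$ to order $\hbar^2$. By the Leibniz rule, everything cancels except
$$t^2\big(\{\{f_1,f_2\},f_3\}-\{f_1,\{f_2,f_3\}\}\big)=0.$$
By the Jacobi identity, this says that $\{f_2,\{f_1,f_3\}\}=0$ for all $f_1,f_2,f_3$, which is false.

An invariant connection defines an invariant subbundle $L\subset J^2$, consisting of the jets whose value and symmetrized Hessian vanish. Each $L_x$ projects isomorphically onto $T_x^*X$. At almost every $x$, the space $L_x$ is preserved by $\{q,\cdot\}$ for all $q\in\calP_3$. Then $\calP_2\subset L_x$ by \eqref{E:Cubics}, a contradiction.
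\end{proof}

\section{Lyapunov Exponents}\label{S:Lyapunov}

In this section, we prove Theorem~\ref{T:Lyapunov}. That Zariski density implies simplicity is due, for independent matrices, to Guivarc'h and Raugi \cite{GR85} and Gol'dsheid and Margulis \cite{GM89}. A version for cocycles is described by Bader and Furman \cite{BF14}. We include a proof along these lines that starts directly from Theorem~\ref{T:Hull}.

Give $T_xX$ the quotient norm induced from $G^{2g}$. The metric on $G$ is bi-invariant, so $\|D\phi^{\pm1}\|\le\mathrm{const}\cdot\|\phi\|$. Equip $\Gamma^\Z\times X$ with the product of $\mu^\Z$ and the volume, and let
$$\sfF(w,x)=((w_{k+1})_{k\in\Z},\,w_0x).$$
This map is ergodic by Lemma~\ref{L:Ergodic} and Kakutani's random ergodic theorem, and Oseledets' theorem applies to the derivative. For $z=(w,x)$, write $x_k$ for the $X$-coordinate of $\sfF^kz$, and put $w_-=(w_k)_{k<0}$ and $w_+=(w_k)_{k\ge0}$.

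Fix $1\le j\le n$, and let $V\subset\Lambda^jTX$ be the kernel of contraction with $\omega$. The group $H_x$ acts irreducibly on $V_x$ and contains an element whose normalized powers converge to an operator of rank one. Trivialize $V$ by measurable orthonormal frames. Let $\Phi(\phi,x)$ be the matrix of $\phi:V_x\to V_{\phi x}$, and let $\Phi_k(z)$ be the product of these matrices over $k$ steps of $\sfF$. Call a probability measure on a projective space \defword{proper} if it gives no mass to proper projective subspaces.

\begin{lemma}\label{L:Stationary}
There are measurable families of proper measures $\nu_x$ and $\nu_x^*$ such that
$$\nu_x=\sum_\phi\mu(\phi)\,\Phi(\phi,\phi^{-1}x)\,\nu_{\phi^{-1}x},\qquad \nu_x^*=\sum_\phi\mu(\phi)\,\Phi(\phi,x)^T\nu^*_{\phi x}.$$
\end{lemma}

\begin{proof}
Solutions exist by the Markov--Kakutani theorem. Let $d$ be the least dimension for which, on a set of $x$ of positive measure, some $d$-dimensional linear subspace has positive $\nu_x$-mass. Suppose that $d<\dim V_x$, and let $m(x)$ be the largest mass of such a subspace. Distinct $d$-dimensional subspaces meet in null sets, so a positive maximum is attained finitely many times.

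We have $m\le\sum\mu(\phi)\,m\circ\phi^{-1}$, and integration shows that equality holds. By strict convexity of the $L^2$ norm, $m$ is $\Gamma$-invariant, and hence it is a positive constant. For $\phi$ in the support of $\mu$, each maximizing subspace at $x$ must then be the image of one at $\phi^{-1}x$. Since $\phi$ preserves volume, the number $l$ of maximizing subspaces is invariant, and so is the set they form.

The product of their Pl\"ucker vectors spans an invariant line in $\Sym^l(\Lambda^dV)$. By Theorem~\ref{T:Hull}, the connected group $H_x$ preserves this line, and hence each of the subspaces. This contradicts irreducibility. The same argument, applied to the dual bundle and the reversed walk, treats $\nu^*$.
\end{proof}

We will use the following fact \cite{Tyl87,AMR05}. For a proper measure $\nu$ on $\mathbb P(\R^d)$, there is a positive definite matrix $S$, unique up to scale, such that
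$$\int \frac{vv^T}{v^TS^{-1}v}\,d\nu(v)=\frac Sd.$$
By uniqueness, an invertible matrix $M$ sends the matrix of $\nu$ to the matrix $MSM^T$ of $M\nu$.

\begin{lemma}\label{L:Tensors}
There are measurable maps $S(z)$ and $S^*(z)$ into the positive semidefinite matrices of trace one, and sets $Y,Y^*\subset X$ of positive measure, with the following properties for almost every $z$.
\begin{enumerate}
\item $S$ depends only on $(w_-,x)$, and $S^*$ only on $(w_+,x)$.
\item Up to scalars, $S(\sfF z)=\Phi_1(z)S(z)\Phi_1(z)^T$ and $S^*(z)=\Phi_1(z)^TS^*(\sfF z)\Phi_1(z)$.
\item Every limit $M$ of the normalized matrices $\Phi_k(\sfF^{-k}z)$, along $k\to\infty$ with $x_{-k}\in Y$, has $\im M=\im S(z)$. Every limit $M$ of the normalized matrices $\Phi_k(z)$, along $k\to\infty$ with $x_k\in Y^*$, has $\ker M=\ker S^*(z)$.
\item $\tr(SS^*)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $x$, the measures $\Phi_k(\sfF^{-k}z)\nu_{x_{-k}}$ form a martingale. Its limit $\nu_z$ depends only on $(w_-,x)$, has mean $\nu_x$, and satisfies $\Phi_1(z)\nu_z=\nu_{\sfF z}$. Choose $Y$ of positive measure on which $\nu_x$ stays in a compact set of proper measures. Almost every orbit visits $Y$ at infinitely many negative times.

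If $M$ is a limit as in (3), pass to a subsequence along which $\nu_{x_{-k}}$ converges to a proper measure $\nu'$. Then $\nu_z=M\nu'$, which is a proper measure on $\mathbb P(\im M)$. In particular, $\im M$ is determined by $\nu_z$. Let $S(z)$ be the matrix of $\nu_z$ on this subspace, extended by zero and normalized. Define $S^*$ in the same way from the martingale $\Phi_k(z)^T\nu^*_{x_k}$. This gives (1)--(3).

For fixed $(w_+,x)$, the mean over $w_-$ of the $\nu_z$-mass of $\ker S^*$ is its $\nu_x$-mass, which is zero. Hence $\im S\not\subset\ker S^*$ almost surely, and this is (4).
\end{proof}

\begin{lemma}\label{L:RankOne}
$S$ and $S^*$ have rank one almost everywhere.
\end{lemma}

\begin{proof}
By ergodicity, the two ranks are constant, and there is a constant $\kappa$ such that
\begin{equation}\label{E:Kappa}
\tr\big((SS^*)^2\big)=\kappa\,(\tr SS^*)^2
\end{equation}
almost everywhere. Let $L_x\subset V_x^{\otimes4}$ be the smallest subspace that contains $S\otimes S$ for almost every $w_-$. By Lemma~\ref{L:Tensors}(2), each $\phi$ in the support of $\mu$ maps $L_x$ into $L_{\phi x}$. Since $\phi$ preserves volume, the dimensions agree. Thus $L$ is $\Gamma$-invariant, and $H_x$ preserves $L_x$ by Theorem~\ref{T:Hull}.

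Equation \eqref{E:Kappa} is linear in $S\otimes S$, and $w_-$ is independent of $(w_+,x)$. So for almost every $z$ it holds on all of $L_x$, and we may replace $S$ by $hSh^T$ for any $h\in H_x$. By irreducibility, there is a rank one limit $M$ of normalized elements of $H_x$ with $MS\ne0$ and $S^*M\ne0$. Substituting $MSM^T$ for $S$ gives $\kappa=1$. This means that $S^{1/2}S^*S^{1/2}$ has rank one, that is, the quadratic form $S^*$ has rank one on $\im S$.

Now take times $k\to\infty$ at which $x_k\in Y^*$ and $S(\sfF^kz)$ lies in a fixed compact set of matrices of the same rank as $S$. Let $M$ be a limit of the normalized $\Phi_k(z)$ along these times. Since $\ker M=\ker S^*(z)$, the matrix $MS(z)M^T$ has rank one. It is also proportional to a limit of the $S(\sfF^kz)$. Hence $S$ has rank one. Negative times give the same conclusion for $S^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Lyapunov}]
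We first show that the top exponent on $V$ is simple. Let $v(z)$ be a unit vector spanning $\im S(z)$. This line field is invariant, so
$$\Theta_k(z)=\frac{\Lambda^2\Phi_k(z)}{|\Phi_k(z)v(z)|^2}$$
is a cocycle. Along the times with $x_k\in Y^*$, every limit $M$ of the normalized $\Phi_k(z)$ has rank one and satisfies $Mv(z)\ne0$. Therefore
\begin{equation}\label{E:Contraction}
\|\Theta_k(z)\|\to0\quad\text{as }k\to\infty\text{ with }x_k\in Y^*.
\end{equation}

Suppose that the top exponent on $V$ is multiple. Then the top exponent of $\Theta$ is nonnegative, and by \eqref{E:Contraction} it is zero. Lift our measure to an ergodic invariant measure on the projectivization of the top Oseledets bundle of $\Theta$. For the lift, the function $\log(|\Theta_1(z)u|/|u|)$ is integrable and has mean zero. By Atkinson's theorem \cite{Atk76}, almost every point of a set of positive measure returns to that set at infinitely many times at which the Birkhoff sum of such a function lies in $(-1,1)$. Applied to the set $\{x\in Y^*\}$, this contradicts \eqref{E:Contraction}.

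Finally, let $\chi_1\ge\dots\ge\chi_{2n}$ be the exponents on $TX$. By invariance of $\omega$ and recurrence, two Oseledets spaces are $\omega$-orthogonal unless their exponents sum to zero. So the spectrum is symmetric, and there is a basis $e_1,\dots,e_{2n}$ of Oseledets vectors in which $e_k$ has exponent $\chi_k$ and pairs only with $e_{2n+1-k}$. Both
$$e_1\wedge\dots\wedge e_j\qquad\text{and}\qquad e_1\wedge\dots\wedge e_{j-1}\wedge e_{j+1}$$
lie in $V$. If $\chi_j=\chi_{j+1}$, both belong to its top Oseledets space, which is impossible. Thus $\chi_j>\chi_{j+1}$ for $1\le j\le n$. The case $j=n$ reads $\chi_n>-\chi_n$, which completes the proof.
\end{proof}

\end{document}
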